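\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newenvironment{proof}{{\noindent{\em Proof:}}}{$\hfill\Box$\medskip}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ot}{\otimes}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{A mixed norm inequality and the entanglement cost of the antisymmetric state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the entanglement cost of the antisymmetric state on $\bC^d\ot\bC^d$ is exactly one ebit for every $d\ge2$. The best previous lower bound for large $d$ was $\log_2(4/3)$. The proof rests on a sharp inequality between the Schatten $4$-norm and a mixed norm with an arbitrary reference system, which shows that the maximal purity of the antisymmetric subspace is multiplicative. We also obtain a strong converse, the large $d$ limit of the regularized relative entropy of entanglement, and a log-Sobolev type inequality which bounds the cost of strongly entangled Werner states independently of $d$.
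\end{abstract}

%******************************************************************************
\section{Introduction}

The entanglement of formation $E_F$ was introduced in~\cite{BDSW} to measure the entanglement needed to prepare a bipartite state $\omega$. The optimal rate at which ebits must be consumed to prepare many copies of $\omega$, by local operations and classical communication (LOCC), is the entanglement cost $E_C$. Hayden, Horodecki and Terhal~\cite{HHT} proved that
\begin{equation}\label{eq:HHT}
E_C(\omega)=\lim_{n\to\infty}\frac1n\,E_F(\omega^{\ot n}).
\end{equation}
The limit cannot be dropped in general, since $E_F$ is not additive~\cite{Shor,Hastings}, and exact values of $E_C$ are rare. Recently Fang~\cite{Fang} found the cost of the Bell-diagonal states, and Dong, Song, Ye, Adesso and Wang~\cite{DSYAW} found the cost of all two-qubit states.

In higher dimensions a standard test case is the antisymmetric state $\alpha_d$, the maximally mixed state on the antisymmetric subspace of $\bC^d\ot\bC^d$. It is a mixture of singlets and satisfies $E_F(\alpha_d)=1$~\cite{VW}. The question whether $E_C(\alpha_d)=1$ goes back to Vidal, D\"ur and Cirac~\cite{VDC}. Shimono~\cite{Shimono} obtained the lower bound $\log_2(d/(d-1))$, and Yura~\cite{Yura} settled the case $d=3$ (see~\cite{MY} for an extension to $d-1$ antisymmetric particles). Christandl, Schuch and Winter~\cite{CSW} used representation theory and linear programming to show that
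\begin{equation}\label{eq:CSW}
\log_2\frac43\le E_C(\alpha_d)\le1 \qquad\text{for all } d .
\end{equation}
To our knowledge these have remained the best bounds for large $d$.

One reason for the difficulty is that several related quantities fail to be additive on this very state. The relative entropy of entanglement of $\alpha_d$ is not additive~\cite{VW}. For each $q>2$ and large $d$, neither is the minimal R\'enyi entropy of order $q$ of the antisymmetric subspace~\cite{GHP}. In addition the squashed entanglement of $\alpha_d$, which is an additive lower bound on $E_C$, tends to zero as $d$ grows~\cite{CSW}.

A general remedy for non-additivity is to prove a one-copy estimate in the presence of an arbitrary reference system. This is the role of the completely bounded (CB) norms~\cite{Pisier,DJKR}, and Beigi and King~\cite{BK} turned it into a method for proving entropy inequalities that tensorize. They work with a mixed norm, defined by an infimum over density matrices on one tensor factor. They characterize the optimal density matrix by its first-order condition, and they pass from norms to entropies by differentiating in the exponent. We follow this last step in proving Theorem~\ref{thm:LS}(ii), and our main argument resembles the first two, but with a different mixed norm. The CB~norm itself gives nothing here: the associated minimal entropy~\cite{DJKR} of the partial trace on the antisymmetric subspace is at most $\log_2(2/(d-1))$, as a maximally entangled input shows.

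In this paper we prove that $E_C(\alpha_d)=1$ for all $d$. More strongly, we show that the R\'enyi entropy of order $2$ is additive for the antisymmetric subspace tensored with any other subspace. By~\cite{GHP}, the order $2$ cannot be raised. The new ingredient is that the first-order condition for the optimizer of the mixed norm controls the error terms in a fourth-moment identity for random phases.

Section~\ref{sec:prelim} fixes the notation and defines the mixed norm, and Section~\ref{sec:main} states the results. The optimizer is studied in Section~\ref{sec:analysis}, and the theorems are proved in the four sections after it. Two standard technical facts are proved in the Appendix.

%******************************************************************************
\section{Preliminaries}\label{sec:prelim}

All Hilbert spaces are complex and finite dimensional, and inner products are linear in the second argument. We write $\log$ for the logarithm to base $2$. The trace is unnormalized, and $\|Y\|_r=(\tr|Y|^r)^{1/r}$ is the Schatten norm.

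A vector $\psi=\sum_{i,j}y_{ij}\,e_i\ot e_j$ shared by Alice and Bob is identified with the matrix $Y=(y_{ij})$, whose rows belong to Alice, and we put $\|\psi\|_r=\|Y\|_r$. Thus $\|\psi\|_2$ is the Hilbert space norm. If $\psi$ is a unit vector then Alice's reduced state is $YY^*$, and its purity is $\|\psi\|_4^4$. We denote the von Neumann entropy of $YY^*$ by $S(\psi)$. Since R\'enyi entropies decrease with their order,
\begin{equation}\label{eq:S-purity}
S(\psi)\ge-\log\|\psi\|_4^4 .
\end{equation}
In a tensor product of bipartite systems, Alice holds all the first factors and Bob all the second factors.

Let $\cH_{AB}=\bC^d\ot\bC^d$ with $d\ge2$. Let $F$ be the flip operator $F(u\ot v)=v\ot u$, and let $P_\pm=(I\pm F)/2$. The antisymmetric subspace $\cA_d$ is the range of $P_-$, and $\alpha_d=P_-/\tr P_-$. The Werner states are the convex combinations of $\alpha_d$ and $P_+/\tr P_+$.

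\subsection{Entanglement measures}

The entanglement of formation $E_F(\omega)$ is the minimum of $\sum_jq_jS(\psi_j)$ over all decompositions $\omega=\sum_jq_j\psi_j\psi_j^*$ into pure states, and $E_C$ is given by~\eqref{eq:HHT}. A state has Schmidt number at most $M$ if it is a mixture of pure states of Schmidt rank at most $M$. The case $M=1$ defines the separable states. The relative entropy of entanglement and its regularization are
\[
E_R(\omega)=\min_{\sigma\text{ separable}}D(\omega\|\sigma),\qquad
E_R^\infty(\omega)=\lim_{n\to\infty}\frac1nE_R(\omega^{\ot n}),
\]
where $D(\omega\|\sigma)=\tr\omega(\log\omega-\log\sigma)$. We also write $D(p\|p_0)$ for the relative entropy of $(p,1-p)$ with respect to $(p_0,1-p_0)$. The maximal purity of a nonzero subspace $\cK$ of a bipartite Hilbert space is
\[
\nu(\cK)=\max\big\{\|\psi\|_4^4:\ \psi\in\cK,\ \|\psi\|_2=1\big\}.
\]

\subsection{A mixed norm with a reference system}

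Let Alice and Bob hold, besides $A$ and $B$, reference systems $R$ and $R'$ of arbitrary dimensions. A vector in $\cH_{AB}\ot\cH_{RR'}$ has the form
\[
X=\sum_{a,b=1}^d(e_a\ot e_b)\ot X_{ab},\qquad X_{ab}\in\cH_{RR'},
\]
and its matrix is the $d\times d$ block matrix $(X_{ab})$. For $w=\sum_{a,b}w_{ab}\,e_a\ot e_b\in\cH_{AB}$ we define
\[
X(w)=\sum_{a,b}w_{ab}X_{ab}.
\]
If $T$ is an operator on $\cH_{AB}$, then $X\circ T$ denotes the block matrix with $(X\circ T)(w)=X(Tw)$. We call $X$ \emph{antisymmetric} if it lies in $\cA_d\ot\cH_{RR'}$. This means that $X_{ba}=-X_{ab}$ for all $a,b$, or equivalently that $X\circ F=-X$. The blocks themselves are not transposed in this condition.

\begin{defn}
A Hermitian operator $\rho$ on $\cH_{AB}$ dominates $X$ if
\begin{equation}\label{eq:dominate}
\|X(w)\|_4^2\le\la w,\rho w\ra\qquad\text{for all }w\in\cH_{AB}.
\end{equation}
The mixed norm of $X$ is defined by
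\[
\|X\|_{[2,4]}^2=\inf\{\tr\rho:\ \rho\text{ dominates }X\}.
\]
\end{defn}

A dominating operator is positive semidefinite, so after rescaling we can write
\[
\|X\|_{[2,4]}=\inf_{\sigma>0,\ \tr\sigma=1}\ \sup_{\|w\|_2=1}\big\|X(\sigma^{-1/2}w)\big\|_4 .
\]
This should be compared with the formula for the non-commutative $(q,p)$-norm used in~\cite{BK}. In the language of Banach spaces, $\|X\|_{[2,4]}$ is the $2$-summing norm of the map $w\mapsto X(w)$ into the Schatten $4$-class~\cite{Pietsch}, although we will not need this fact.

%******************************************************************************
\section{Main results}\label{sec:main}

Our main result determines the cost of the antisymmetric state.

\begin{thm}\label{thm:cost}
For all $d\ge2$ and $n\ge1$ the following hold.
\begin{enumerate}
\item[{\rm (i)}] $E_F(\alpha_d^{\ot n})=n$, and therefore $E_C(\alpha_d)=1$. Moreover $E_C(\omega)\ge1$ for every state $\omega$ supported on $\cA_d$.
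\item[{\rm (ii)}] If $\sigma$ is a state on $\cH_{AB}^{\ot n}$ with Schmidt number at most $M$, then
\[
\tr\big(\sigma P_-^{\ot n}\big)\le\big(M\,2^{-n}\big)^{1/2}.
\]
\item[{\rm (iii)}] The regularized relative entropy of entanglement satisfies
\[
\frac12\le E_R^\infty(\alpha_d)\le\frac12+\frac12\log\frac d{d-1}.
\]
\end{enumerate}
\end{thm}

The upper bound in (iii) is due to Vollbrecht and Werner~\cite{VW}. The lower bound improves the value $\frac12\log\frac43$ of~\cite{CSW}, and it shows that $E_R^\infty(\alpha_d)\to\frac12$ as $d\to\infty$.

Theorem~\ref{thm:cost} is a consequence of the following tensorization property.

\begin{thm}\label{thm:mult}
For every $d\ge2$ and every nonzero subspace $\cK$ of a bipartite Hilbert space,
\[
\nu(\cA_d\ot\cK)=\frac12\,\nu(\cK).
\]
In particular $\nu(\cA_d^{\ot n})=2^{-n}$.
\end{thm}

Next we consider vectors which are only partly antisymmetric. For $0<\mu\le1$ let
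\begin{equation}\label{eq:Omega}
\Omega_\mu=\frac{P_-}{\mu+\sqrt2\,(1-\mu)}+\frac{P_+}{\mu}.
\end{equation}
We obtain an inequality of hypercontractive type, and from it one of log-Sobolev type.

\begin{thm}\label{thm:LS}
Let $d\ge2$, $n\ge1$ and $0<\mu\le1$.
\begin{enumerate}
\item[{\rm (i)}] Every $\psi\in\cH_{AB}^{\ot n}$ satisfies $\|\psi\|_4^2\le\la\psi,\Omega_\mu^{\ot n}\psi\ra$.
\item[{\rm (ii)}] Every unit vector $\psi\in\cH_{AB}^{\ot n}$ satisfies $S(\psi)\ge-2\,\la\psi,\log(\Omega_\mu^{\ot n})\,\psi\ra$.
\item[{\rm (iii)}] If $\omega$ is a state on $\cH_{AB}$ with $p=\tr(\omega P_-)\ge1/\sqrt2$, then
\[
E_C(\omega)\ge2\,D\big(p\,\big\|\,1/\sqrt2\big).
\]
\end{enumerate}
\end{thm}

The bound in (iii) does not depend on $d$, and it equals $1$ at $p=1$. It applies in particular to Werner states, but it does not determine their cost for $p<1$.

All of these results come from a single inequality for block matrices, which may be useful elsewhere.

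\begin{thm}\label{thm:norm}
For every $d\ge2$, all reference systems $R,R'$, and every antisymmetric $X\in\cH_{AB}\ot\cH_{RR'}$,
\begin{equation}\label{eq:norm}
\|X\|_4^4\le\frac12\,\|X\|_{[2,4]}^4 .
\end{equation}
\end{thm}

Without antisymmetry the inequality holds with constant $1$ (Lemma~\ref{lem:basic}), so the point is the factor $\frac12$. To obtain it we average the square of~\eqref{eq:dominate} over random product vectors $w$. The left side then produces $\|X\|_4^4$ twice, and the right side produces $(\tr\rho)^2$, but both sides also contain error terms. The difficulty is to compare these terms, and for this we use the fact that $\rho$ can be taken optimal.

We add some remarks on consequences and sharpness. First, an LOCC protocol that starts from $\kappa n$ ebits produces a state of Schmidt number at most $2^{\kappa n}$. By Theorem~\ref{thm:cost}(ii) its squared fidelity with $\alpha_d^{\ot n}$ is at most $2^{-(1-\kappa)n/2}$. Thus an exponential strong converse holds at every rate $\kappa<1$. Second, Wilde~\cite{Wilde} showed that the entanglement cost of the Werner--Holevo channel $Y\mapsto((\tr Y)I-Y^t)/(d-1)$ equals $E_C(\alpha_d)$, so this cost is also one ebit. Third, by the Stinespring representation, Theorem~\ref{thm:mult} says that the maximal output purity of the channel $Y\mapsto\tr_BY$ on $\cA_d$ is multiplicative with every other channel.

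Finally, Theorem~\ref{thm:mult} shows that the minimal R\'enyi entropy of order $q$ on $\cA_d^{\ot n}$ equals $n$ for all $0\le q\le2$. The example of~\cite{GHP} shows that this range is the largest one valid for all $d$. Indeed, the block matrix $X_{ab}=e_ae_b^*-e_be_a^*$ lies in $\cA_d\ot\cA_d$, and after normalization its largest squared singular value is $(d-1)/(2d)$. Its R\'enyi entropy of order $q>2$ is therefore at most $\frac q{q-1}\log\frac{2d}{d-1}$, which is less than $2$ for large $d$.

%******************************************************************************
\section{Analysis of the mixed norm}\label{sec:analysis}

In this section $X\in\cH_{AB}\ot\cH_{RR'}$ is fixed. We use single letters $x=(a,b)$ and $y=(a',b')$ for pairs of indices, and write
\[
e_x=e_a\ot e_b,\qquad X_x=X_{ab},\qquad\rho_{xy}=\la e_x,\rho e_y\ra .
\]
We begin with two elementary properties of domination.

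\begin{lemma}\label{lem:basic}
Suppose that $\rho$ dominates $X$.
\begin{enumerate}
\item[{\rm (a)}] For every operator $T$ on $\cH_{AB}$, the operator $T^*\rho T$ dominates $X\circ T$.
\item[{\rm (b)}] $\|X\|_4^2\le\tr\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is~\eqref{eq:dominate} applied to $Tw$. For (b), let $C_b$ be the $b$-th block column of $X$. Then $XX^*=\sum_bC_bC_b^*$ and $C_b^*C_b=\sum_aX_{ab}^*X_{ab}$, so
\[
\|X\|_4^2=\|XX^*\|_2\le\sum_b\|C_bC_b^*\|_2=\sum_b\|C_b^*C_b\|_2\le\sum_x\|X_x\|_4^2\le\sum_x\rho_{xx}.
\]
\end{proof}

We call $\rho$ \emph{optimal} for $X$ if it dominates $X$ and $\tr\rho=\|X\|_{[2,4]}^2$. A \emph{contact point} of $\rho$ is a vector $v$ with $\|X(v)\|_4^2=\la v,\rho v\ra$. The next lemma says that the contact points of an optimizer resolve the identity. It is a version of John's optimality condition~\cite{John}, and its proof is in Appendix~\ref{app:contact}.

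\begin{lemma}\label{lem:john}
An optimal $\rho$ exists. For every optimal $\rho$ there are contact points $v_1,\dots,v_m$ such that
\begin{equation}\label{eq:john}
\sum_{i=1}^mv_iv_i^*=I_{AB}.
\end{equation}
\end{lemma}

Domination bounds the blocks of $X$ from above in terms of $\rho$. Optimality gives a bound in the opposite direction. To state it we define
\begin{equation}\label{eq:N}
N(v,w)=\|X(v)^*X(w)\|_2^2+\|X(v)X(w)^*\|_2^2,\qquad N_{xy}=N(e_x,e_y).
\end{equation}

\begin{lemma}\label{lem:reverse}
If $\rho$ is optimal for $X$, then for every $w\in\cH_{AB}$,
\begin{equation}\label{eq:reverse}
\sum_xN(e_x,w)\ge2\,\|\rho w\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that every contact point $v$ satisfies
\begin{equation}\label{eq:contact}
N(v,w)\ge2\,|\la v,\rho w\ra|^2 .
\end{equation}
Put $Y=X(v)$, $Z=X(w)$ and $s=\la v,\rho v\ra$, so that $s=\|Y^*Y\|_2=\|YY^*\|_2$. If $s=0$ then $\rho v=0$, because $\rho\ge0$, and there is nothing to prove. So assume $s>0$. The function
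\[
z\mapsto\la v+zw,\rho(v+zw)\ra^2-\|Y+zZ\|_4^4,\qquad z\in\bC,
\]
is a polynomial in $z$ and $\bar z$. It is nonnegative by~\eqref{eq:dominate}, and it vanishes at $z=0$. Hence its linear part, which is
\[
4\,{\rm Re}\Big(z\,\big[\,s\,\la v,\rho w\ra-\tr(Y^*YY^*Z)\,\big]\Big),
\]
vanishes for all $z$. This gives
\[
s\,\la v,\rho w\ra=\tr\big((Y^*Y)(Y^*Z)\big)=\tr\big((YY^*)(ZY^*)\big).
\]
Applying the Cauchy--Schwarz inequality to each of the two traces and dividing by $s$, we get
\[
|\la v,\rho w\ra|\le\|Y^*Z\|_2,\qquad|\la v,\rho w\ra|\le\|ZY^*\|_2=\|YZ^*\|_2 .
\]
This proves~\eqref{eq:contact}.

For fixed $w$ we have $N(v,w)=\|Z^*X(v)\|_2^2+\|X(v)Z^*\|_2^2$, and $X(v)$ is linear in $v$. So $N(v,w)=\la v,Kv\ra$ for some positive semidefinite operator $K$ on $\cH_{AB}$. Using~\eqref{eq:john} twice we conclude that
\[
\sum_xN(e_x,w)=\tr K=\sum_iN(v_i,w)\ge2\sum_i|\la v_i,\rho w\ra|^2=2\,\|\rho w\|_2^2 .
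\]
\end{proof}

We turn to the two averages mentioned after Theorem~\ref{thm:norm}. For $x=(a,b)$ and $y=(a',b')$ we write
\[
x\bowtie y\qquad\text{if}\qquad a\ne a'\ \text{ and }\ b\ne b' .
\]
Let $u,v\in\bC^d$ be random vectors whose $2d$ coordinates are independent and uniformly distributed on the unit circle.

\begin{lemma}\label{lem:phases}
\begin{enumerate}
\item[{\rm (a)}] For every $X$,
\begin{equation}\label{eq:phase-X}
\bE\,\|X(u\ot v)\|_4^4=\|X\|_4^4+\|X\circ F\|_4^4+\sum_{x\bowtie y}N_{xy}-\sum_y\|X_y\|_4^4 .
\end{equation}
\item[{\rm (b)}] If $\rho$ is Hermitian and both of its partial traces are diagonal matrices, then
\begin{equation}\label{eq:phase-rho}
\bE\,\la u\ot v,\rho(u\ot v)\ra^2=(\tr\rho)^2+\sum_{x\bowtie y}|\rho_{xy}|^2 .
\end{equation}
\end{enumerate}
In both formulas the sum over $x\bowtie y$ runs over ordered pairs $(x,y)$.
\end{lemma}

\begin{proof}
(a) Expanding the norm gives
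\[
\|X(u\ot v)\|_4^4=\sum u_{a_1}\bar u_{a_2}u_{a_3}\bar u_{a_4}\,v_{b_1}\bar v_{b_2}v_{b_3}\bar v_{b_4}\,
\tr\big(X_{a_1b_1}X_{a_2b_2}^*X_{a_3b_3}X_{a_4b_4}^*\big).
\]
We have $\bE\,u_{a_1}\bar u_{a_2}u_{a_3}\bar u_{a_4}=J_1(a)+J_2(a)-J_0(a)$, where
\[
J_1(a)=\delta_{a_1a_2}\delta_{a_3a_4},\qquad J_2(a)=\delta_{a_1a_4}\delta_{a_2a_3},\qquad J_0(a)=J_1(a)J_2(a),
\]
and the same formula holds for $v$. Let $\Sigma_{ij}$ be the sum of the traces above, weighted by $J_i(a)J_j(b)$. The two mixed pairings give
\begin{align*}
\Sigma_{21}&=\sum_{a,a',b,b'}\tr\big(X_{ab}X_{a'b}^*X_{a'b'}X_{ab'}^*\big)=\tr(XX^*)^2=\|X\|_4^4,\\
\Sigma_{12}&=\sum_{a,a',b,b'}\tr\big(X_{ab}X_{ab'}^*X_{a'b'}X_{a'b}^*\big)=\|X\circ F\|_4^4,
\end{align*}
since the blocks of $X\circ F$ are $X_{ba}$. The two equal pairings give
\[
\Sigma_{11}+\Sigma_{22}=\sum_{x,y}\Big(\tr(X_xX_x^*X_yX_y^*)+\tr(X_xX_y^*X_yX_x^*)\Big)=\sum_{x,y}N_{xy}.
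\]
In the same way, with $x=(a,b)$ and $y=(a',b')$,
\[
\Sigma_{01}+\Sigma_{02}=\sum_{x,y:\ a=a'}N_{xy},\qquad
\Sigma_{10}+\Sigma_{20}=\sum_{x,y:\ b=b'}N_{xy},\qquad
\Sigma_{00}=\sum_y\|X_y\|_4^4 .
\]
The expectation in~\eqref{eq:phase-X} is therefore
\[
\|X\|_4^4+\|X\circ F\|_4^4+\Big(\sum_{x,y}-\sum_{a=a'}-\sum_{b=b'}\Big)N_{xy}+\sum_y\|X_y\|_4^4 .
\]
By inclusion and exclusion the third term equals $\sum_{x\bowtie y}N_{xy}-\sum_yN_{yy}$. Since $N_{yy}=2\|X_y\|_4^4$, we obtain~\eqref{eq:phase-X}.

(b) We have $\la u\ot v,\rho(u\ot v)\ra=\sum_{x,y}\bar u_au_{a'}\bar v_bv_{b'}\,\rho_{xy}$. The terms with $x=y$ add up to $\tr\rho$. The terms with $a=a'$ and $b\ne b'$ add up to $\sum_{b\ne b'}\bar v_bv_{b'}(\tr_A\rho)_{bb'}=0$, and likewise the terms with $a\ne a'$ and $b=b'$ add up to zero. The remaining functions $\bar u_au_{a'}\bar v_bv_{b'}$, indexed by $x\bowtie y$, are distinct nontrivial characters of the torus. As the whole sum is real, Parseval's identity gives~\eqref{eq:phase-rho}.
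\end{proof}

\subsection{Restriction to antisymmetric vectors}

When $X$ is antisymmetric, the error term in~\eqref{eq:phase-X} is at least as large as the one in~\eqref{eq:phase-rho}.

\begin{lemma}\label{lem:compare}
Let $X$ be antisymmetric and let $\rho$ be optimal for $X$. Then $\rho=P_-\rho P_-$, and for every $y$,
\begin{equation}\label{eq:compare}
\sum_{x:\ x\bowtie y}N_{xy}\ \ge\ \|X_y\|_4^4+\sum_{x:\ x\bowtie y}|\rho_{xy}|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $X\circ P_-=X$, Lemma~\ref{lem:basic}(a) shows that $P_-\rho P_-$ dominates $X$. Optimality forces $\tr(P_+\rho)=0$, and as $\rho\ge0$ this means that $\rho=P_-\rho P_-$.

Fix $y=(a',b')$. If $a'=b'$ then $X_y=0$ and $\rho e_y=0$, so both sides of~\eqref{eq:compare} vanish. Assume from now on that $a'\ne b'$. For $x=(a,b)$ write $\bar x=(b,a)$. Antisymmetry gives $N_{\bar xy}=N_{xy}$, and $N_{xy}=0$ if $a=b$.

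We claim that if $a\ne b$ then $x\bowtie y$ or $\bar x\bowtie y$. The first relation fails only if $a=a'$ or $b=b'$. The second fails only if $b=a'$ or $a=b'$. Each of the four ways in which both can fail implies $a=b$ or $a'=b'$, which proves the claim.

It follows that the indices $x\bowtie y$ carry at least half of the sum $\sum_xN_{xy}$. Lemma~\ref{lem:reverse} with $w=e_y$ now yields
\[
\sum_{x:\ x\bowtie y}N_{xy}\ \ge\ \frac12\sum_xN_{xy}\ \ge\ \sum_x|\rho_{xy}|^2\ \ge\ \rho_{yy}^2+\sum_{x:\ x\bowtie y}|\rho_{xy}|^2 ,
\]
where the last step uses that $y\bowtie y$ is false. Finally $\rho_{yy}^2\ge\|X_y\|_4^4$ by~\eqref{eq:dominate}.
\end{proof}

%******************************************************************************
\section{Proof of Theorem~\ref{thm:norm}}

Let $X$ be antisymmetric and let $\rho$ be optimal for $X$. By Lemma~\ref{lem:compare} the operator $\rho$ commutes with $F$, so its two partial traces are the same $d\times d$ matrix. Choose a unitary $V$ such that $V^*(\tr_B\rho)V$ is diagonal, and put
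\[
X'=X\circ(V\ot V),\qquad\rho'=(V\ot V)^*\rho\,(V\ot V).
\]
As a block matrix, $X'=(V^t\ot I_R)\,X\,(V\ot I_{R'})$. Hence $X'$ is antisymmetric and $\|X'\|_4=\|X\|_4$. Lemma~\ref{lem:basic}(a), applied to $V\ot V$ and to its inverse, shows that $\|X'\|_{[2,4]}=\|X\|_{[2,4]}$ and that $\rho'$ is optimal for $X'$. We may therefore assume that both partial traces of $\rho$ are diagonal.

Square~\eqref{eq:dominate} at $w=u\ot v$ and take expectations. Since $X\circ F=-X$, Lemma~\ref{lem:phases} gives
\[
2\,\|X\|_4^4+\sum_{x\bowtie y}N_{xy}-\sum_y\|X_y\|_4^4\ \le\ (\tr\rho)^2+\sum_{x\bowtie y}|\rho_{xy}|^2 .
\]
On the other hand, summing~\eqref{eq:compare} over $y$ gives
\[
\sum_{x\bowtie y}N_{xy}-\sum_y\|X_y\|_4^4\ \ge\ \sum_{x\bowtie y}|\rho_{xy}|^2 .
\]
Subtracting the second inequality from the first we obtain
\[
2\,\|X\|_4^4\le(\tr\rho)^2=\|X\|_{[2,4]}^4,
\]
which is~\eqref{eq:norm}.

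%******************************************************************************
\section{Proof of Theorem~\ref{thm:mult}}

Let $X\in\cA_d\ot\cK$ be a unit vector. Then $X$ is antisymmetric and all its blocks lie in $\cK$. Hence $X(w)\in\cK$ for every $w$, and
\[
\|X(w)\|_4^2\le\nu(\cK)^{1/2}\,\|X(w)\|_2^2=\la w,\rho w\ra,\qquad\text{where }\ \rho_{xy}=\nu(\cK)^{1/2}\,\la X_x,X_y\ra .
\]
So $\rho$ dominates $X$, and $\tr\rho=\nu(\cK)^{1/2}$. Theorem~\ref{thm:norm} gives $\|X\|_4^4\le\nu(\cK)/2$.

Equality is attained by the product of the singlet $(e_1\ot e_2-e_2\ot e_1)/\sqrt2$, which has purity $\frac12$, with an optimal vector in $\cK$. The formula $\nu(\cA_d^{\ot n})=2^{-n}$ follows by induction, starting from $\cK=\bC\ot\bC$.

%******************************************************************************
\section{Proof of Theorem~\ref{thm:cost}}

\subsection{Proof of (i)}

Let $\omega$ be supported on $\cA_d$. Every vector that occurs in a decomposition of $\omega^{\ot n}$ lies in $\cA_d^{\ot n}$. By Theorem~\ref{thm:mult} and~\eqref{eq:S-purity}, each such unit vector has $S(\psi)\ge n$. Thus $E_F(\omega^{\ot n})\ge n$, and $E_C(\omega)\ge1$ by~\eqref{eq:HHT}.

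The state $\alpha_d$ is the uniform mixture of the singlets $(e_a\ot e_b-e_b\ot e_a)/\sqrt2$ with $a<b$, each of which has entropy $1$. Taking tensor products gives $E_F(\alpha_d^{\ot n})\le n$.

\subsection{Proof of (ii)}

By linearity it is enough to treat $\sigma=\phi\phi^*$, where $\phi$ is a unit vector of Schmidt rank at most $M$. Such a vector satisfies $\|\phi\|_{4/3}\le M^{1/4}$. Let $\psi=P_-^{\ot n}\phi$. H\"older's inequality and Theorem~\ref{thm:mult} give
\[
\|\psi\|_2^2=\la\psi,\phi\ra\le\|\psi\|_4\,\|\phi\|_{4/3}\le2^{-n/4}M^{1/4}\,\|\psi\|_2 .
\]
Hence $\tr(\sigma P_-^{\ot n})=\|\psi\|_2^2\le(M\,2^{-n})^{1/2}$.

\subsection{Proof of (iii)}

Let $\sigma$ be separable. Relative entropy does not increase under the measurement $\{P_-^{\ot n},I-P_-^{\ot n}\}$, so part (ii) with $M=1$ gives
\[
D(\alpha_d^{\ot n}\|\sigma)\ge-\log\tr\big(\sigma P_-^{\ot n}\big)\ge\frac n2 .
\]
This is the lower bound.

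For the upper bound we recall the two-copy construction behind the result of~\cite{VW}. Let $\phi$ be the product of the maximally entangled vectors $d^{-1/2}\sum_ae_a\ot e_a$ on $A_1A_2$ and on $B_1B_2$. Then
\[
\la\phi,(P_-\ot P_-)\phi\ra=\frac14\Big(2-\frac2d\Big)=\frac{d-1}{2d}.
\]
Average $\phi\phi^*$ over the local unitaries $U\ot U$ on $A_1B_1$, and independently on $A_2B_2$. The result is a separable state of the form $\frac{d-1}{2d}\,\alpha_d^{\ot2}+\sigma'$, where $\sigma'\ge0$ is supported on the orthogonal complement of $\cA_d^{\ot2}$. Therefore $E_R(\alpha_d^{\ot2})\le\log\frac{2d}{d-1}$, and the claim follows because $E_R$ is subadditive.

%******************************************************************************
\section{Proof of Theorem~\ref{thm:LS}}

\subsection{Proof of (i)}

Since $\Omega_1=I$ and $\|\psi\|_4\le\|\psi\|_2$, we may assume $\mu<1$. We first show that for any $X$, antisymmetric or not, and any $\rho$ that dominates it,
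\begin{equation}\label{eq:weighted}
\|X\|_4^2\le\tr(\rho\,\Omega_\mu).
\end{equation}
Put $t_\pm=\tr(\rho P_\pm)$, $c=\mu+\sqrt2\,(1-\mu)$ and $\gamma=\mu/c$. We split $X$ as
\[
X=X\circ(P_++\gamma P_-)+(1-\gamma)\,X\circ P_- .
\]
The block matrix $X\circ P_-$ is antisymmetric. Applying Lemma~\ref{lem:basic} to the first term, and Lemma~\ref{lem:basic}(a) and Theorem~\ref{thm:norm} to the second, we find
\[
\|X\|_4\le\big(t_++\gamma^2t_-\big)^{1/2}+2^{-1/4}(1-\gamma)\,t_-^{1/2}.
\]
Now use $(\xi+\eta)^2\le\xi^2/\mu+\eta^2/(1-\mu)$ together with $1-\gamma=\sqrt2\,(1-\mu)/c$. This gives
\[
\|X\|_4^2\le\frac{t_+}\mu+\Big(\frac{\gamma^2}\mu+\frac{(1-\gamma)^2}{\sqrt2\,(1-\mu)}\Big)t_-=\frac{t_+}\mu+\frac{t_-}c ,
\]
which is~\eqref{eq:weighted}.

We prove (i) by induction on $n$, the case $n=0$ being trivial. Regard $\psi$ as a block matrix $X$ over the first copy of $\cH_{AB}$, with the other $n-1$ copies as the reference system. By the induction hypothesis, $X$ is dominated by
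\[
\rho_{xy}=\big\la X_x,\Omega_\mu^{\ot(n-1)}X_y\big\ra .
\]
The matrix of $\Omega_\mu$ in the basis $\{e_x\}$ is real and symmetric, so
\[
\tr(\rho\,\Omega_\mu)=\sum_{x,y}(\Omega_\mu)_{xy}\,\rho_{xy}=\la\psi,\Omega_\mu^{\ot n}\psi\ra .
\]
Hence~\eqref{eq:weighted} completes the induction.

\subsection{Proof of (ii)}

Write $\Omega=\Omega_\mu^{\ot n}$. Part (i) and the interpolation lemma of Appendix~\ref{app:interp} give
\[
\ln\|\psi\|_{r(\theta)}\le\frac12\ln\la\psi,\Omega^\theta\psi\ra,\qquad r(\theta)=\frac4{2-\theta},\quad0\le\theta\le1 .
\]
For a unit vector both sides vanish at $\theta=0$, so we may compare their derivatives there, as in the passage from hypercontractivity to the log-Sobolev inequality in~\cite{Gross,BK}.

If $\lambda_j$ are the nonzero squared singular values of $\psi$, the left side equals $r^{-1}\ln\sum_j\lambda_j^{r/2}$. Since $r(0)=2$ and $r'(0)=1$, its derivative at $0$ is $\frac14\sum_j\lambda_j\ln\lambda_j$. The derivative of the right side is $\frac12\la\psi,(\ln\Omega)\psi\ra$. Dividing by $\ln2$ we get
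\[
-\frac14\,S(\psi)\le\frac12\,\la\psi,(\log\Omega)\psi\ra,
\]
as required.

\subsection{Proof of (iii)}

Averaging (ii) over an arbitrary decomposition of $\omega^{\ot n}$ gives $E_F(\omega^{\ot n})\ge-2n\tr(\omega\log\Omega_\mu)$. By~\eqref{eq:HHT} and~\eqref{eq:Omega},
\[
E_C(\omega)\ge2p\log\big(\mu+\sqrt2\,(1-\mu)\big)+2(1-p)\log\mu\qquad\text{for all }0<\mu\le1 .
\]
If $1/\sqrt2\le p<1$ we choose $\mu=(1-p)/(1-1/\sqrt2)$. Then $\mu+\sqrt2\,(1-\mu)=\sqrt2\,p$, and the right side equals $2D(p\|1/\sqrt2)$. If $p=1$ we let $\mu\to0$.

%******************************************************************************
\appendix
\vspace{.2in}
\begin{center}
{\Large\bf Appendix}
\end{center}

\section{Proof of Lemma~\ref{lem:john}}\label{app:contact}

The set of operators that dominate $X$ is closed, contains all large multiples of $I$, and consists of positive semidefinite operators. So the trace attains its minimum on this set.

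Let $\rho$ be optimal. Let $\mathcal C$ be the compact set of its contact points of norm one, and let $\Lambda$ be the convex cone generated by $\{vv^*:v\in\mathcal C\}$, with $\Lambda=\{0\}$ if $\mathcal C$ is empty. The generators form a compact set of operators of trace one, so $\Lambda$ is closed. A scalar multiple of a contact point is again a contact point. Thus it suffices to show that $I\in\Lambda$.

Suppose not. By the separation theorem there is a Hermitian $H$ with $\tr H<0$ and $\la v,Hv\ra\ge0$ for all $v\in\mathcal C$. After adding a small positive multiple of $I$ to $H$, we may assume that $\tr H<0$ and $\la v,Hv\ra>0$ on $\mathcal C$.

The set of unit vectors $w$ with $\la w,Hw\ra\le0$ is compact and does not meet $\mathcal C$. On this set the continuous function $\la w,\rho w\ra-\|X(w)\|_4^2$ is therefore bounded below by a positive constant. It follows that for small $\epsilon>0$ the operator $\rho+\epsilon H$ satisfies~\eqref{eq:dominate} on this set. It also satisfies~\eqref{eq:dominate} at all other unit vectors, since there $\la w,Hw\ra>0$. So $\rho+\epsilon H$ dominates $X$ and has smaller trace than $\rho$, a contradiction.

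\section{An interpolation lemma}\label{app:interp}

The following is a special case of Stein's interpolation theorem for Schatten norms.

\begin{lemma}
Let $\Omega$ be a positive definite operator on a bipartite Hilbert space such that $\|\psi\|_4\le\|\Omega^{1/2}\psi\|_2$ for all $\psi$. Then for $0\le\theta\le1$ and $r=4/(2-\theta)$,
\[
\|\psi\|_r\le\|\Omega^{\theta/2}\psi\|_2\qquad\text{for all }\psi .
\]
\end{lemma}

\begin{proof}
The conjugate exponent of $r$ is given by $1/r'=1/2+\theta/4$. Let $Y$ be a matrix of the same shape as $\psi$ with $\|Y\|_{r'}=1$, and let $Y=\sum_js_j\,\xi_j\eta_j^*$ be its singular value decomposition, with all $s_j>0$. For $0\le{\rm Re}\,z\le1$ define
\[
Y(z)=\sum_js_j^{\,r'(1/2+z/4)}\,\xi_j\eta_j^*,\qquad f(z)=\tr\Big(Y(z)^t\,\big(\Omega^{(\theta-z)/2}\psi\big)\Big),
\]
where the vector $\Omega^{(\theta-z)/2}\psi$ is regarded as a matrix. The function $f$ is analytic and bounded on the strip.

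If ${\rm Re}\,z=0$ then $\|Y(z)\|_2=1$, so $|f(z)|\le\|\Omega^{\theta/2}\psi\|_2$. If ${\rm Re}\,z=1$ then $\|Y(z)\|_{4/3}=1$, so H\"older's inequality and the hypothesis give
\[
|f(z)|\le\big\|\Omega^{(\theta-z)/2}\psi\big\|_4\le\big\|\Omega^{(\theta+1-z)/2}\psi\big\|_2=\|\Omega^{\theta/2}\psi\|_2 .
\]
By the three-lines theorem, $|\tr(Y^t\psi)|=|f(\theta)|\le\|\Omega^{\theta/2}\psi\|_2$. Taking the supremum over $Y$ proves the lemma.
\end{proof}

%******************************************************************************
\begin{thebibliography}{99}

\bibitem{BK} S.~Beigi and C.~King, Hypercontractivity and the logarithmic Sobolev inequality for the completely bounded norm, J.~Math.~Phys. {\bf 57}, 015206 (2016).

\bibitem{BDSW} C.~H.~Bennett, D.~P.~DiVincenzo, J.~A.~Smolin and W.~K.~Wootters, Mixed-state entanglement and quantum error correction, Phys.~Rev.~A {\bf 54}, 3824 (1996).

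\bibitem{CSW} M.~Christandl, N.~Schuch and A.~Winter, Entanglement of the antisymmetric state, Commun.~Math.~Phys. {\bf 311}, 397 (2012).

\bibitem{DJKR} I.~Devetak, M.~Junge, C.~King and M.~B.~Ruskai, Multiplicativity of completely bounded $p$-norms implies a new additivity result, Commun.~Math.~Phys. {\bf 266}, 37 (2006).

\bibitem{DSYAW} D.-D.~Dong, X.-K.~Song, L.~Ye, G.~Adesso and D.~Wang, Entanglement cost of an arbitrary state of two qubits, arXiv:2611.40180 (2026).

\bibitem{Fang} K.~Fang, Entanglement cost of quantum depolarization, arXiv:2610.00187 (2026).

\bibitem{Gross} L.~Gross, Logarithmic Sobolev inequalities, Amer.~J.~Math. {\bf 97}, 1061 (1975).

\bibitem{GHP} A.~Grudka, M.~Horodecki and \L.~Pankowski, Constructive counterexamples to the additivity of the minimum output R\'enyi entropy of quantum channels for all $p>2$, J.~Phys.~A {\bf 43}, 425304 (2010).

\bibitem{Hastings} M.~B.~Hastings, Superadditivity of communication capacity using entangled inputs, Nature Physics {\bf 5}, 255 (2009).

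\bibitem{HHT} P.~M.~Hayden, M.~Horodecki and B.~M.~Terhal, The asymptotic entanglement cost of preparing a quantum state, J.~Phys.~A {\bf 34}, 6891 (2001).

\bibitem{John} F.~John, Extremum problems with inequalities as subsidiary conditions, in \emph{Studies and Essays Presented to R.~Courant}, Interscience, 187--204 (1948).

\bibitem{MY} K.~Matsumoto and F.~Yura, Entanglement cost of antisymmetric states and additivity of capacity of some quantum channels, J.~Phys.~A {\bf 37}, L167 (2004).

\bibitem{Pietsch} A.~Pietsch, Absolut $p$-summierende Abbildungen in normierten R\"aumen, Studia Math. {\bf 28}, 333 (1967).

\bibitem{Pisier} G.~Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque {\bf 247} (1998).

\bibitem{Shimono} T.~Shimono, Lower bound for entanglement cost of antisymmetric states, arXiv:quant-ph/0203039 (2002).

\bibitem{Shor} P.~W.~Shor, Equivalence of additivity questions in quantum information theory, Commun.~Math.~Phys. {\bf 246}, 453 (2004).

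\bibitem{VDC} G.~Vidal, W.~D\"ur and J.~I.~Cirac, Entanglement cost of bipartite mixed states, Phys.~Rev.~Lett. {\bf 89}, 027901 (2002).

\bibitem{VW} K.~G.~H.~Vollbrecht and R.~F.~Werner, Entanglement measures under symmetry, Phys.~Rev.~A {\bf 64}, 062307 (2001).

\bibitem{Wilde} M.~M.~Wilde, Entanglement cost and quantum channel simulation, Phys.~Rev.~A {\bf 98}, 042338 (2018).

\bibitem{Yura} F.~Yura, Entanglement cost of three-level antisymmetric states, J.~Phys.~A {\bf 36}, L237 (2003).

\end{thebibliography}

\end{document}
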